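\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Conjecture}[Thm]{Conjecture}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\lc}{\operatorname{lc}}
\newenvironment{pf}[1]{\par\medskip\noindent\textbf{proof}(#1):\ }{\begin{flushright}$\Box$\end{flushright}}

\begin{document}
\title{On the $n$-or-$\infty$ conjecture for star-shaped hypersurfaces with an elliptic orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study closed Reeb orbits on star-shaped hypersurfaces in $\R^{2n}$, with no convexity assumption. We show that a single elliptic orbit without sum resonances forces at least $n$ prime closed orbits. We also show that a non-degenerate hypersurface with a single non-resonant elliptic orbit has exactly $n$ or infinitely many. The main tool is the $\Z_p$-equivariant pair of pants product.
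\end{abstract}

\section{Introduction and main results}
This section describes the problem and our results. Standard terminology is recalled in Section 2. Throughout, $Y$ is the smooth boundary of a compact strictly star-shaped domain in $\R^{2n}$, $n\ge 2$, and an orbit means a closed orbit of its Reeb flow. An irrational ellipsoid has exactly $n$ prime orbits. We are concerned with the following form of a well-known conjecture (see \cite{CGG4}).

\begin{Conjecture}[$n$-or-$\infty$ conjecture]\label{conj}\
\begin{enumerate}
\item (Multiplicity) $Y$ has at least $n$ prime orbits.
\item (Hofer-Zehnder) If $Y$ is non-degenerate and has finitely many prime orbits, then it has exactly $n$.
\end{enumerate}
\end{Conjecture}

The conjecture holds for $n=2$ (\cite{CGHHL}). In higher dimensions, most of what is known assumes dynamical convexity, which means that every orbit has index at least $n+1$. In the non-degenerate case, Long-Zhu \cite{LZ} proved the first part for convex $Y$ and Gutt-Kang \cite{GK} for dynamically convex $Y$. \c{C}ineli, Ginzburg and G\"urel removed the non-degeneracy assumption (\cite{CGG2}). They also proved the second part for dynamically convex $Y$ if $Y=-Y$ (\cite{CGG2}) or $n=3$, and obtained the upper bound $2n-3$ for all $n\ge3$ (\cite{CGG4}).

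For non-degenerate $Y$, the first part is also known under weaker conditions on the indices or mean indices of all orbits (\cite{DLLW,GGM,FZ}). Upper bounds are available when all good orbits have indices of the same parity (\cite{Gu,DLLW}). Each of these higher-dimensional results restricts every orbit of the flow. For general $Y$ and $n\ge3$, even the existence of a second orbit is open. Our main assumption concerns only the linearized return map of one orbit.

\begin{Def}
Let $x$ be a prime orbit whose linearized return map is symplectically conjugate to the direct sum of the rotations by $2\pi\theta_1,\dots,2\pi\theta_{n-1}$. We call $x$ definite if it has no sum resonance, that is,
\begin{equation}\label{sumres}
m_1\theta_1+\dots+m_{n-1}\theta_{n-1}\notin\Z\quad\text{for all }m\in\Z_{\ge0}^{n-1}\setminus\{0\}.
\end{equation}
We call $x$ non-resonant if the same holds for all $m\in\Z^{n-1}\setminus\{0\}$.
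\end{Def}

Condition (\ref{sumres}) is familiar from Moser's work on formal stability \cite{Mo}. We impose no twist condition and no Diophantine condition.

\begin{Thm}\label{main}
Suppose that $Y$, possibly degenerate, has a definite orbit. Then $Y$ has at least $n$ prime orbits. If their number is finite, then the rational filtered symplectic cohomology of the domain is one-dimensional at every positive action level. If in addition $Y$ is non-degenerate, then it is dynamically convex.
\end{Thm}

\begin{Thm}\label{exact}
Suppose that $Y$ is non-degenerate and has a non-resonant orbit. Then $Y$ has exactly $n$ or infinitely many prime orbits. In the first case, their periods and Floquet multipliers are those of an irrational ellipsoid.
\end{Thm}

A definite orbit can also be detected by counting. For non-degenerate $Y$, let $M_j$ be the number of good orbits of index $j$, iterates included.

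\begin{Thm}\label{index}
Suppose that $Y$ is non-degenerate and has finitely many prime orbits. Assume that $M_{n-1}\neq M_{n+1}$, or that $M_j=0$ for a single $j\ge n-2$. Then $Y$ has a definite orbit, and hence is dynamically convex.
\end{Thm}

Together with the results of \cite{CGG2,CGG4} quoted above, this gives the following.

\begin{Cor}
Let $n\ge3$ and let $Y$ be non-degenerate with finitely many prime orbits. Assume that $Y$ has a definite orbit, or that some integer $j\ge n-2$ is not the index of any orbit. Then the number of prime orbits lies between $n$ and $2n-3$. It equals $n$ if $n=3$ or $Y=-Y$.
\end{Cor}

We do not prove Conjecture \ref{conj} for all $Y$. Theorems \ref{main} and \ref{exact} settle both parts for hypersurfaces with a non-resonant orbit. Our method says much less when every elliptic orbit has a sum resonance, because the local products on which it relies then vanish.

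The idea comes from Sugimoto's work on non-contractible Hamiltonian orbits \cite{Su}, which builds on \cite{Se,SZ,Sh}. There, the Floer differential of a $p$-th iterate is viewed as the leading term of the equivariant differential, and the equivariant pair of pants product identifies the latter with the differential of the original map. We make this comparison for multiplication operators instead of differentials. As a result, a product which is non-zero at large action is also non-zero at action $p$ times smaller (Lemma \ref{rank}). A definite orbit gives long non-zero products running from very negative to very positive action. Scaling them down, we find that the orbit carries a class which is invertible up to a small error in action (Proposition \ref{inverse}).

Two further ideas are borrowed. The use of long action intervals on which the filtered cohomology has maximal dimension is due to \cite{CGG2}. Non-vanishing products of iterates of elliptic orbits were used in \cite{GH,CGG1}.

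\section{Preliminaries}
Here we fix notations and collect the facts from non-equivariant Floer theory that we need.

\subsection{Elementary notations}
Let $r$ be the function on $\R^{2n}$ which is homogeneous of degree two and equals $1$ on $Y$. Signs are chosen so that the Hamiltonian flow of $r$ is the Reeb flow. There is nothing to prove if $Y$ has infinitely many prime orbits. So we assume from now on that the prime orbits are $z_1,\dots,z_\kappa$, with periods $A_1,\dots,A_\kappa$, and we put
\[
c=\min_i A_i,\qquad \Spec=A_1\Z\cup\dots\cup A_\kappa\Z .
\]
For $k\neq0$, the iterate $z_i^k$ has period $kA_i$ and multiplicity $|k|$. It runs backwards if $k<0$. Backward iterates are auxiliary and are never included when we count orbits.

$Y$ is non-degenerate if no orbit has $1$ as a multiplier. If all iterates of a prime orbit $z$ are non-degenerate, their Conley-Zehnder indices are given by
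\begin{equation}\label{cz}
\mu(z^k)=kh+\sum_{j=1}^{e}\big(2\lfloor k\theta_j\rfloor+1\big)\qquad(k\neq0)
\end{equation}
(see \cite{Lo,CGG4}). Here $h\in\Z$, $e\le n-1$, and the $\exp(2\pi i\theta_j)$ are the Krein-positive multipliers on the unit circle. The irrational numbers $\theta_j$ are the rotation numbers of $z$. The mean index is $\Delta(z)=h+2\sum\theta_j$, and $|\mu(z^k)-k\Delta(z)|\le n-1$.

We call $z$ alternating if $h$ is odd, which forces $e\le n-2$. Even iterates of alternating orbits are bad, and all other orbits are good. If $e=n-1$ and (\ref{sumres}) holds, then all multipliers are Krein-definite. The linearized return map is then conjugate to a sum of rotations, so $z$ is definite. We write $\{\cdot\}$ for the fractional part.

\begin{Lem}\label{kron}
Let $x$ be a definite orbit. For every sufficiently large prime $p$ and every $\eta>0$, the integers $k\equiv1\pmod p$ with $\{k\theta_j\}<\eta$ for all $j$ form a non-empty set with bounded gaps.
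\end{Lem}
\begin{pf}{Lemma \ref{kron}}
Let $\Gamma\subset(\R/\Z)^{n-1}$ be the closed subgroup generated by $\theta=(\theta_j)$. Its Lie algebra is the orthogonal complement of the span of $\{m\in\Z^{n-1}\mid m\cdot\theta\in\Z\}$. This span is a rational subspace, so by (\ref{sumres}) it contains no non-zero vector with non-negative entries. By Gordan's theorem, the Lie algebra contains a vector with positive entries. Hence $\Gamma\cap(0,\eta)^{n-1}$ is a non-empty open subset of $\Gamma$. If $p$ does not divide the number of components of $\Gamma$, then $p\Gamma=\Gamma$. So the translation by $p\theta$ is minimal, and the orbit of $\theta$ visits this open set with bounded gaps.
\end{pf}

\subsection{Floer cohomology theory}
Let $\K$ be $\Q$ or $\F_p$ with $p$ odd. For $t\in\R\setminus\Spec$, let $V(t)$ be the $\Z$-graded Floer cohomology over $\K$ of a Hamiltonian of slope $t$, that is, one equal to $tr+\mathrm{const}$ at infinity. For $t>0$, this is the filtered symplectic cohomology at level $t$. For $t\in\Spec$, we put $V(t)=V(t+\epsilon)$ and $V(t^-)=V(t-\epsilon)$ with $\epsilon>0$ small. We write $d(t)=\dim V(t)$. The following properties are known.

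\begin{itemize}
\item[(F1)] For $0\le t<c$, $V(t)$ is spanned by the unit $1$, which has degree $0$. For $t\notin\Spec$, $V^j(-t)$ is dual to $V^{2n-j}(t)$.
\item[(F2)] The pair of pants product $V(s)\otimes V(t)\to V(s+t)$ is associative and preserves degrees. For $0\le\delta<c$, multiplication by $1\in V(\delta)$ is the continuation map $V(t)\to V(t+\delta)$. This map is an isomorphism if $[t,t+\delta]\cap\Spec=\emptyset$.
\item[(F3)] There is $C>0$, independent of $\K$, such that $V(t)\to V(t+C)$ is zero for all $t\ge0$ (\cite{GS,CGG2}).
\item[(F4)] The function $d$ is bounded (\cite{CGG3}).
\end{itemize}
For (F1) and (F2), see \cite{Ri,CO}. Slopes of either sign are allowed: on every Riemann surface below, the Hamiltonian term at infinity is $X_r\otimes\beta$ with $\beta$ a closed $1$-form, so the maximum principle applies. Property (F4) also follows from (F3) and the uniform bound on the local Floer cohomology of iterates in \cite{Mc}.

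\subsection{Local Floer cohomology}
Let $\widetilde r$ be a smooth non-decreasing function of $r$ which is constant near the origin and equals $r$ for $r\ge1$. Let $\psi:\R\to\R$ be smooth, even and convex, with $\psi(0)=0$, $\psi''(0)>0$ and $\psi'=1$ on $[1,\infty)$. For $\tau\in\Spec\setminus\{0\}$, small $\epsilon>0$ and large $R$, we put
\[
H_{\tau,\epsilon}=\tau\widetilde r+\epsilon\,\psi(\widetilde r-R).
\]
Its $1$-periodic orbits are of two kinds. Each Reeb orbit $z$ of period $\tau$ gives a circle of orbits in $\{r=R\}$, of action zero. The remaining orbits lie in $\{r\le1\}$ and have action $\epsilon R+O(1)$, which is positive for large $R$.

The differential increases the action. So, after a small perturbation, the orbits of the second kind span a subcomplex. By the maximum principle it computes $V(\tau^-)$. The quotient is the sum of the local Floer complexes of the circles. We obtain an exact sequence
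\begin{equation}\label{les}
\cdots\to V^j(\tau^-)\to V^j(\tau)\to\bigoplus_{z\text{ of period }\tau}HF^j_{loc}(z)\to V^{j+1}(\tau^-)\to\cdots,
\end{equation}
which does not depend on $\epsilon$ and $R$, by continuation. We use two facts about the local groups.

\begin{itemize}
\item[(L1)] Let $z$ be non-degenerate. If $z$ is bad, then $HF_{loc}(z)=0$. If $z$ is good, then $HF_{loc}(z)\cong H^*(S^1)$, placed in degrees $n-1-\mu(z)$ and $n-\mu(z)$ (\cite{BO}). We write $e_z$ for the generator of lower degree.
\item[(L2)] Over $\Q$, for any isolated orbit $z$, we have $HF_{loc}(z)\cong E\otimes H^*(S^1)$ for some graded vector space $E$. This is the vanishing of the shift operator in the local Gysin sequence (\cite{GG1}, Section 2).
\end{itemize}

Let $x$ be a definite orbit of period $1$. For $k\neq0$ and $a\in V(k)$, let $\lc_k(a)\in\K$ be the coefficient of $e_{x^k}$ in the image of $a$ in (\ref{les}). By (\ref{cz}), $e_{x^k}$ has even degree.

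\begin{Lem}\label{product}
Let $k,l$ be non-zero integers with $\{k\theta_j\}+\{l\theta_j\}<1$ for all $j$. Then $k+l\neq0$, and for $a\in V(k)$, $b\in V(l)$ we have
\[
\lc_{k+l}(ab)=\pm\lc_k(a)\lc_l(b).
\]
\end{Lem}
\begin{pf}{Lemma \ref{product}}
The first claim holds because $\{k\theta_j\}+\{-k\theta_j\}=1$. Let $\beta_1,\beta_2$ be closed $1$-forms on the pair of pants such that $\beta_i$ equals $dt$ on the $i$-th input and on the output, and vanishes on the other input. We compute the product with a small perturbation of the Hamiltonian term $H_{k,\epsilon}\beta_1+H_{l,\epsilon'}\beta_2$. The output Hamiltonian is $H_{k+l,\epsilon+\epsilon'}$.

The two Hamiltonians Poisson commute. So the energy of a solution is the action of the output minus the actions of the inputs, up to an arbitrarily small error. The product therefore descends to the quotient complexes, where it counts solutions of arbitrarily small energy. As the perturbation tends to zero, these converge to solutions of zero energy. A solution of zero energy is tangent to the Reeb direction in $\{r=R\}$, so its image is a single prime orbit. Thus $\lc_{k+l}(ab)$ is determined by the local product
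\[
HF_{loc}(x^k)\otimes HF_{loc}(x^l)\to HF_{loc}(x^{k+l}).
\]
By (\ref{cz}) and our assumption, the degree of $e_{x^{k+l}}$ is the sum of the degrees of $e_{x^k}$ and $e_{x^l}$. It remains to show that $e_{x^k}e_{x^l}=\pm e_{x^{k+l}}$.

The same compactness argument shows that the local product is unchanged by deformations in which the Hamiltonians commute and the three circles remain uniformly isolated. Rescaling the normal directions, we deform the contact form near $x$ to its linearization. We may then use symplectic coordinates $(\varphi,v,w)\in\R/\Z\times\R\times\mathbb{C}^{n-1}$ in which
\[
r-R=v+\pi\textstyle\sum_j\theta_j|w_j|^2 .
\]
Next we deform $\psi(r-R)$ to $\psi(v)$ through $\psi(v+\sigma\pi\sum\theta_j|w_j|^2)$, $\sigma\in[0,1]$. The circle $\{v=0,w=0\}$ stays Morse-Bott throughout. Now the equation splits, and we treat the factors separately.

On $\R/\Z\times\R$, the substitution $\varphi\mapsto\varphi-\int(k\beta_1+l\beta_2)$ removes the terms $kv$ and $lv$. What is left is the product for the small Hamiltonians $\epsilon\psi(v)$ and $\epsilon'\psi(v)$. This is the cup product of $H^*(S^1)$, in which $1\cdot1=1$.

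On the $j$-th copy of $\mathbb{C}$ the equation is linear, of index
\[
2\big(\lfloor k\theta_j\rfloor+\lfloor l\theta_j\rfloor-\lfloor(k+l)\theta_j\rfloor\big)=0 .
\]
A solution has zero energy, so it is parallel. It decays at the ends, so it vanishes. Hence the zero solution is the only one and is regular (compare \cite{Se,CGG1}). It contributes $\pm1$.
\end{pf}

\section{$\Z_p$-equivariant Floer theory}
We now recall the equivariant theory and draw two consequences, Lemmas \ref{rank} and \ref{lift}. In this section $\K=\F_p$. Slopes are tacitly increased by a small amount so that they avoid $\Spec$.

Let $H$ have slope $t$ and a non-degenerate $p$-th iterate $H^{(p)}$. The equivariant Floer complex is
\[
CF_{\Z_p}(pt)=CF(H^{(p)})\otimes\F_p[[u]]\langle\xi\rangle,\qquad\deg u=2,\quad\deg\xi=1 .
\]
It is a finitely generated free complex over $\F_p[[u]]$, and we write $HF_{\Z_p}(pt)$ for its cohomology. The differential counts Floer cylinders coupled to gradient lines of a $\Z_p$-invariant Morse function on $S^\infty$ (see \cite{SZ}, or Section 3 of \cite{Su}). It does not decrease the action. The reduction modulo $u$ is an extension of complexes
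\begin{equation}\label{modu}
0\to CF(H^{(p)})\,\xi\to CF_{\Z_p}(pt)/u\to CF(H^{(p)})\to0 .
\end{equation}

The next theorem is due to Shelukhin-Zhao, following Seidel's result for $p=2$. We apply it to the time-one map of $H$ on a large domain $\{r\le\mathrm{const}\}$.

\begin{Thm}[\cite{Se,SZ}]\label{pants}
The equivariant pair of pants product
\[
\mathcal{P}:H(\Z_p,CF(H)^{\otimes p})\to HF_{\Z_p}(pt)
\]
is an isomorphism after inverting $u$. With $u$ inverted, the quasi-Frobenius map identifies its domain with $V(t)\otimes\F_p((u))\langle\xi\rangle$, naturally with respect to cochain maps.
\end{Thm}

We also need a Cartan relation. It was proved by Wilkins for $p=2$ (\cite{Wi}), and by Seidel-Wilkins in quantum cohomology for all $p$ (\cite{SW}). The argument below is theirs.

\begin{Lem}\label{cartan}
Let $a\in V(s)$ have even degree. There is an $\F_p[[u]]$-linear cochain map $\Sigma_a:CF_{\Z_p}(pt)\to CF_{\Z_p}(pt+ps)$ with the following properties.
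\begin{enumerate}
\item Modulo $u$, it respects (\ref{modu}) and induces multiplication by $a^p$ on the cohomology of both outer terms.
\item On cohomology, $\Sigma_a\circ\mathcal{P}=\mathcal{P}\circ(a\,\cdot)^{\otimes p}$.
\end{enumerate}
\end{Lem}
\begin{pf}{Lemma \ref{cartan}}
Represent $a$ by a cocycle for a regular Floer datum of slope $s$. Consider $\R\times\R/\Z$ with $p$ additional inputs at the points $(0,j/p)$, each carrying this datum. The group $\Z_p$ acts by rotation. Choose an invariant closed $1$-form $\beta$ with period $pt$ at the main input and period $s$ at each additional input. Choose Floer data parametrized by $S^\infty$ which are $\Z_p$-equivariant, invariant under the shift of $S^\infty$, and given by $\beta$ at infinity. The action on $S^\infty$ is free, so generic data are regular. There is no bubbling, since $\R^{2n}$ is exact.

We define $\Sigma_a$ as one defines an equivariant continuation map, by counting solutions coupled to gradient lines, with the cocycle inserted at every additional input. The cocycle has even degree, so its $p$-th tensor power is cyclically invariant. Hence $\Sigma_a$ is a cochain map. Only constant gradient lines contribute to the outer terms of (\ref{modu}), and they give the ordinary product with $p+1$ inputs. This proves the first property.

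For the second, let $\zeta=\exp(2\pi i/p)$ and $0<\sigma<1$. Consider $\mathbb{C}$ with an output at infinity, inputs $\zeta^j$ carrying the cocycle, and inputs $\sigma\zeta^j$ carrying $CF(H)$. This is a family of surfaces with $\Z_p$-action. As $\sigma\to0$, it breaks into the surfaces which define $\mathcal{P}$ and $\Sigma_a$. As $\sigma\to1$, it breaks into the surface which defines $\mathcal{P}$ and $p$ pairs of pants. These are permuted freely, so they can carry one and the same regular datum, independent of $S^\infty$. Counting solutions in the family gives a cochain homotopy between the two compositions.
\end{pf}

By (F4), $d$ attains a maximum $D$.

\begin{Lem}\label{free}
We have $d(t)\le d(pt)$ for all $t$. If $d(t)=D$, then $HF_{\Z_p}(pt)$ is free over $\F_p[[u]]$, and (\ref{modu}) gives an exact sequence
\[
0\to V(pt)\,\xi\to HF_{\Z_p}(pt)/u\to V(pt)\to0 .
\]
\end{Lem}
\begin{pf}{Lemma \ref{free}}
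By Theorem \ref{pants}, $HF_{\Z_p}(pt)$ has rank $2d(t)$. If it has $m$ cyclic torsion summands, then the universal coefficient theorem and (\ref{modu}) give
\[
2d(t)+2m=\dim H\big(CF_{\Z_p}(pt)/u\big)\le2d(pt)\le2D .
\]
If $d(t)=D$, then $m=0$ and the connecting map of (\ref{modu}) vanishes.
\end{pf}

The first assertion is the Smith inequality of \cite{Se,SZ}. As in \cite{CGG2}, we choose an open interval $I\subset(0,\infty)$ on which $d=D$, and put
\[
\mathcal{S}=\bigcup_{i\ge1}\big(p^iI\cup(-p^iI)\big).
\]
This open set contains arbitrarily long intervals, and $p\mathcal{S}\subset\mathcal{S}$. By Lemma \ref{free} and (F1), $d=D$ on $p^{-1}\mathcal{S}$, and in particular on $\mathcal{S}$.

\begin{Lem}\label{rank}
Let $a\in V(s)$ have even degree and suppose that $d(t)=d(t+s)=D$. Then
\[
\rk\big(a^p:V(pt)\to V(pt+ps)\big)\le\rk\big(a:V(t)\to V(t+s)\big).
\]
\end{Lem}
\begin{pf}{Lemma \ref{rank}}
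By Lemma \ref{free}, $\Sigma_a$ induces a map between free $\F_p[[u]]$-modules. By Theorem \ref{pants} and Lemma \ref{cartan}, its rank over $\F_p((u))$ is twice the right hand side. Its reduction modulo $u$ is block triangular, and both diagonal blocks are multiplication by $a^p$. So the rank of the reduction is at least twice the left hand side. Reduction modulo $u$ does not increase the rank of a matrix.
\end{pf}

\begin{Lem}\label{lift}
Let $z$ be a good non-degenerate orbit of period $\tau\neq0$ whose multiplicity is prime to $p$. Suppose that $d=D$ near $\tau/p$. Then $e_z$ is the image in (\ref{les}) of a homogeneous class in $V(\tau)$.
\end{Lem}
\begin{pf}{Lemma \ref{lift}}
Let $H$ be a small generic perturbation of $H_{\tau,\epsilon}/p$. The action filtration on the equivariant complex of $H^{(p)}$ gives an exact sequence
\[
HF_{\Z_p}(\tau)\to\bigoplus_{z'\text{ of period }\tau}HF_{\Z_p,loc}(z')\to HF_{\Z_p}(\tau^-).
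\]
The last module is free by Lemma \ref{free}. The multiplicity of $z$ is prime to $p$, so $\Z_p$ acts freely on the circle of $z$ and on the orbits into which it splits. The cohomology of $\Z_p$ with coefficients in a free module is killed by $u$. Filtering by action, we see that $HF_{\Z_p,loc}(z)$ is a torsion module. So it maps to zero, and lies in the image of $HF_{\Z_p}(\tau)$.

Now filter the local complex of $z$ by the degree in $u$ and $\xi$. The first page of the spectral sequence is $HF_{loc}(z)\otimes\F_p[[u]]\langle\xi\rangle$. The $i$-th differential lowers the Floer degree by $i-1$, so it vanishes on $e_z$ for $i\ge2$. The first differential vanishes on $e_z$ too, because $\Z_p$ acts trivially on the line $\F_pe_z$. Thus $e_z$ extends to an equivariant class. We lift this class to $HF_{\Z_p}(\tau)$ and set $u=\xi=0$.
\end{pf}

\section{Proof of the main theorem: definite case}
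This section contains the proof of Theorem \ref{main}. We rescale $Y$ so that the definite orbit $x$ has period $1$, so $c\le1$. We fix a large prime $p$ as in Lemma \ref{kron} and work over $\F_p$.

\begin{Prop}\label{inverse}
Let $P$ be a power of $p$ such that $\delta=1/P<c$. There are an integer $k\ge2$ with $[k-1,k+1]\subset\mathcal{S}$ and homogeneous classes $a\in V(k)$, $a'\in V(\delta-k)$ such that $aa'=1\in V(\delta)$.
\end{Prop}
\begin{pf}{Proposition \ref{inverse}}
The set $\mathcal{S}$ contains arbitrarily long intervals. So Lemma \ref{kron} gives $k\ge2$, prime to $p$, with $[k-1,k+1]\subset\mathcal{S}$ and
\[
P\{k\theta_j\}<\min\big(\{\theta_j\},1-\{\theta_j\}\big)\quad\text{for all }j .
\]
It follows that
\begin{equation}\label{nocarry}
\{(1+ik)\theta_j\}=\{\theta_j\}+i\{k\theta_j\}\qquad(-P\le i\le P).
\end{equation}
Both $k$ and $1-Pk=P(\delta-k)$ are prime to $p$ and lie in $\mathcal{S}$. By Lemma \ref{lift}, there are homogeneous classes of even degree
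\[
a\in V(k),\quad b\in V(1-Pk),\qquad\lc_k(a)=\lc_{1-Pk}(b)=1 .
\]
By (\ref{nocarry}), Lemma \ref{product} applies to the pair $(k,1+ik)$ for $-P\le i<P$. Using it $2P$ times, we get $\lc_{1+Pk}(a^{2P}b)=\pm1$. In particular, the map
\[
(a^2)^P:V\big(P(\delta-k)\big)\to V\big(P(\delta+k)\big)
\]
is not zero. All the numbers $p^i(\delta\pm k)$, $i\ge0$, lie in $\mathcal{S}$. So we can apply Lemma \ref{rank} repeatedly to the powers of $a^2$, and we find that
\[
a^2:V(\delta-k)\to V(\delta+k)
\]
is not zero. Hence $a:V(\delta-k)\to V(\delta)$ is not zero. By (F1), its image contains $1$.
\end{pf}

\begin{pf}{Theorem \ref{main}}
We apply Proposition \ref{inverse} with $\delta<c/(2\kappa+2)$. An interval of length $c/2$ contains at most $\kappa$ points of $\Spec$. So there are intervals
\[
[t_-,t_-+\delta]\subset(k-c/2,k),\qquad[t_+,t_++\delta]\subset(k,k+c/2)
\]
which do not meet $\Spec$. By (F2), the compositions
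\begin{equation}\label{factor}
V(t_\pm)\xrightarrow{\ a'\ }V(t_\pm+\delta-k)\xrightarrow{\ a\ }V(t_\pm+\delta)
\end{equation}
are isomorphisms. The middle space is one-dimensional by (F1), and $t_+\in\mathcal{S}$. Therefore $D=1$. On the other hand, $d(t)\ge d(t/p^i)=1$ for $t>0$ and large $i$. So $d(t)=1$ for all $t>0$.

The Floer complex is defined over $\Z$. By the universal coefficient theorem, $V(t)$ is one-dimensional over $\Q$ as well, and lies in the same degree. Call this degree $g(t)$. We have proved the second assertion.

Next we count orbits, working over $\Q$. Let $\tau\in\Spec$ be positive. The sum of the local groups in (\ref{les}) has dimension $0$ or $2$. In the first case $g(\tau)=g(\tau^-)$. In the second case the sum lies in degrees $g(\tau)$ and $g(\tau^-)-1$, which are adjacent by (L2). So in all cases
\begin{equation}\label{drop}
g(\tau^-)-g(\tau)\in\{0,2\}.
\end{equation}
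The middle space in (\ref{factor}) has degree $2n$ for $t_-$ and degree $0$ for $t_+$. Hence $g(t_-)-g(t_+)=2n$. By (\ref{drop}), the interval $(t_-,t_+)$ contains at least $n$ points of $\Spec$. It is shorter than $c$, so these points are periods of iterates of different prime orbits. Thus $\kappa\ge n$.

Finally, let $Y$ be non-degenerate and let $z$ be a prime orbit of period $\tau$. Lemma \ref{lift} gives $g(\tau)=n-1-\mu(z)$. The other local generator then has degree $n-\mu(z)=g(\tau^-)-1$. By (F1) and (\ref{drop}) we have $g(\tau^-)\le0$, so $\mu(z)\ge n+1$. By (\ref{cz}), $\mu(z^{k+1})-\mu(z^k)\ge\mu(z)-(n-1)>0$ for $k\ge1$. So $Y$ is dynamically convex.
\end{pf}

\section{Non-resonant case}
We turn to Theorem \ref{exact}. By Theorem \ref{main}, $Y$ is dynamically convex, and the following result applies.

\begin{Thm}[\cite{CGG2}, see Theorem 2.1 in \cite{CGG4}]\label{cgg}
Let $Y$ be non-degenerate and dynamically convex, with finitely many prime orbits. Then exactly $n$ prime orbits are non-alternating, and distinct prime orbits have incommensurable periods. The good orbits have indices $n+1,n+3,\dots$, each occurring once. On the set of all orbits, the index is a non-decreasing function of the period.
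\end{Thm}

We have to exclude alternating orbits. In general this cannot be done by index considerations (\cite{CGG4}), but non-resonance makes it possible. We use the comparison of frequencies from \cite{GG2,CGG4}, in the following form. Let $\mathcal{G}$ be the abelian group generated by symbols $[w]$, for irrational $w\in\R/\Z$, subject to $[-w]=-[w]$.

\begin{Lem}\label{unique}
Let $w_i$ be finitely many irrational numbers and $m_i\in\Z$. If $\sum m_i\lfloor kw_i\rfloor$ is an affine function of $k\ge1$, then $\sum m_i[w_i]=0$ in $\mathcal{G}$.
\end{Lem}
\begin{pf}{Lemma \ref{unique}}
Suppose not. We may assume that all $m_i\neq0$ and that the $\pm w_i$ are distinct modulo $\Z$. The sequence $\sum m_i(\{kw_i\}-\frac12)$ is affine and bounded, hence constant. Let $w$ be irrational. By equidistribution and the Fourier series of the sawtooth function, the mean over $k$ of $(\{kw_i\}-\frac12)\exp(-2\pi ikw)$ is non-zero exactly when $w\in\Z w_i$ modulo $\Z$. Since the $w_i$ are irrational and finite in number, one of them is not an integer multiple of any other modulo $\Z$. Taking it as $w$, we find that its coefficient is zero, a contradiction.
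\end{pf}

\begin{pf}{Theorem \ref{exact}}
By the frequency of a prime orbit we mean the reciprocal of its period. Let $x_1,\dots,x_n$ be the non-alternating prime orbits, with frequencies $\lambda_1,\dots,\lambda_n$, where $x_1$ is non-resonant. Let $y_1,\dots,y_q$ be the alternating ones, with frequencies $2f_1,\dots,2f_q$. The number of good orbits of period at most $\tau$ is
\[
G(\tau)=\sum_i\lfloor\lambda_i\tau\rfloor+\sum_j\big(\lfloor2f_j\tau\rfloor-\lfloor f_j\tau\rfloor\big).
\]
By Theorem \ref{cgg}, an orbit of period $\tau$ has index $n-1+2G(\tau)$ if it is good, and $n+2G(\tau)$ if it is bad.

Let $z$ be a prime orbit of frequency $\nu$, and put $\tau=k/\nu$. The terms coming from $z$ itself, together with the constant, add up to $n-1+2k$ if $z$ is non-alternating and to $n+k$ otherwise. So (\ref{cz}) and Lemma \ref{unique} show that the rotation numbers of $z$ satisfy
\begin{equation}\label{weights}
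\sum_{i=1}^{e}[\theta_i]=\sum_i[\lambda_i/\nu]+\sum_j\big([2f_j/\nu]-[f_j/\nu]\big),
\end{equation}
where the terms coming from $z$ are omitted.

By a line we mean a one-dimensional $\Q$-subspace $L$ of $\R/\Q$. The group $\mathcal{G}$ is a direct sum over lines, so (\ref{weights}) holds on each line separately. Orient $L$ and count each symbol on $L$ with the sign of its argument. Each term $[2w]-[w]$ counts as zero. This gives two rules:
\begin{itemize}
\item a line containing exactly one $\theta_i$ contains some $\lambda_i/\nu$;
\item a line containing exactly one $\lambda_i/\nu$ contains some $\theta_i$.
\end{itemize}

The rotation numbers of $x_1$ span $n-1$ independent lines. By the first rule, $\lambda_1,\dots,\lambda_n$ are linearly independent over $\Q$. By the second rule, every $x_i$ then has exactly one rotation number on each of the $n-1$ lines spanned by the $\lambda_l/\lambda_i$, $l\neq i$.

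Now take $z=y_j$, so that $e\le n-2$. The $n$ non-zero classes $\lambda_i/\nu\in\R/\Q$ satisfy at most one linear relation. By the second rule, they cannot lie on $n$ different lines. So two of them, say $\lambda_i/\nu$ and $\lambda_l/\nu$, lie on one line $L$, and the rest lie on $n-2$ other distinct lines. These other lines use up all rotation numbers of $y_j$. Thus $f_j$ belongs to $\Pi=\Q\lambda_i+\Q\lambda_l$, and the part of (\ref{weights}) on $L$ is zero. The plane $\Pi$ is determined by $f_j$, since $f_j$ is not commensurable with any $\lambda_i$.

Suppose that $q>0$. Fix such a plane $\Pi$ and let $J=\{j\mid f_j\in\Pi\}$. For $j\in J$, we apply the homomorphism $[w]\mapsto w\in\R/\Q$ to the part of (\ref{weights}) on $L$. It shows that the positive number $\lambda_i+\lambda_l+\sum_{j'\in J}f_{j'}$ is a rational multiple of $f_j$. The $f_j$ are incommensurable, so $J$ has one element, and we write $f$ for the corresponding $f_j$. The equation on $L$ now reads $[\lambda_i/2f]+[\lambda_l/2f]=0$. Hence $\lambda_i+\lambda_l=2mf$ for an integer $m\ge1$.

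We return to $z=x_i$ and put $w=\lambda_l/\lambda_i$. On the line spanned by $w$, the right hand side of (\ref{weights}) is
\[
[w]+\Big[\frac{1+w}{m}\Big]-\Big[\frac{1+w}{2m}\Big].
\]
Modulo $\Q$, the three arguments are $w$, $w/m$ and $w/2m$, so no cancellation occurs. But the left hand side is a single symbol. This contradiction shows that $q=0$.

So there are exactly $n$ prime orbits. By (\ref{weights}), the rotation numbers of $x_i$ are the $\lambda_l/\lambda_i$, $l\neq i$, modulo $\Z$. These are the rotation numbers on the ellipsoid with the same periods.
\end{pf}

\section{Existence of a definite orbit}
It remains to prove Theorem \ref{index}. In this section $Y$ is non-degenerate, and we do not assume that it has a definite orbit. We work over $\F_p$, with $p$ to be chosen.

\begin{Lem}\label{step}
Let $\tau\in\mathcal{S}$ be positive, and suppose that all orbits of period $\tau$ have multiplicity prime to $p$. In the passage from $V(\tau^-)$ to $V(\tau)$, each good orbit $z$ of period $\tau$ removes one dimension in degree $n+1-\mu(z)$ and adds one in degree $n-1-\mu(z)$. There is no other change.
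\end{Lem}
\begin{pf}{Lemma \ref{step}}
We have $d(\tau)=d(\tau^-)$. So the image of $V(\tau)$ in (\ref{les}) has half the dimension of the sum of the local groups. By (L1) and Lemma \ref{lift}, this image is the span of the $e_z$. The generators of degree $n-\mu(z)$ therefore map to a basis of the kernel of $V(\tau^-)\to V(\tau)$.
\end{pf}

We apply this near a time of index recurrence, in the sense of \cite{LZ,GG1}.

\begin{Lem}\label{window}
Let $L>0$ and $0<\eta<1$. For every sufficiently large prime $p$, there are arbitrarily large $T$ and even integers $k_i$ with the following properties.
\begin{enumerate}
\item $|k_iA_i-T|<\eta$, and $k_i\theta$ is within $\eta$ of an integer for every rotation number $\theta$ of $z_i$.
\item $[T-L,T+L]\subset\mathcal{S}$, and every orbit with period in this interval has multiplicity prime to $p$.
\end{enumerate}
\end{Lem}
\begin{pf}{Lemma \ref{window}}
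A linear flow on a torus returns near its starting point with bounded gaps. So for any $\eta$, the times $T$ with the first property have bounded gaps. Choose such a time $T^0>L+2$ for $\eta/2$, with integers $k_i^0$, and let $p>2\max k_i^0$. Put $T=T^0+pT^1$ and $k_i=k_i^0+pk_i^1$, where $(T^1,k_i^1)$ has the first property for $\eta/2p$. The possible $T^1$ have bounded gaps, so we can arrange that $T$ is large and $[T-L,T+L]\subset\mathcal{S}$. An orbit with period in this interval has multiplicity $k_i+l$ with $|l|<k_i^0$. Modulo $p$ this is $k_i^0+l$, which lies strictly between $0$ and $p$.
\end{pf}

\begin{pf}{Theorem \ref{index}}
Call $\rho_i=\Delta(z_i)/A_i$ the ratio of $z_i$ and of its iterates. By (F3), for $t>C$ the space $V(t)$ injects into the cohomology of the cone of $V(t-C)\to V(t)$. This cone is built from the local groups of the orbits with period in $(t-C,t]$. So there are constants $D_0$ and $B\ge2n$, independent of $p$, such that $d(t)\le D_0$ and every degree in $V(t)$ is within $B$ of some $-\rho_it$. For large $t$ this gives a splitting $V(t)=\bigoplus_\rho V_\rho(t)$ according to the ratio. In Lemma \ref{step}, an orbit of ratio $\rho$ affects only $V_\rho$.

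\emph{Step 1: all ratios are positive.} (Negative ratios were excluded in \cite{CGG3}.) Suppose that $\rho=\rho_i\le0$, and take an interval $[T-L,T+L]$ from Lemma \ref{window}. By Lemma \ref{step}, $\dim V_\rho$ is constant on it. Each degree in $V_\rho(t)$ is within $B$ of the non-decreasing function $-\rho t$. So the sum of the degrees of a homogeneous basis drops by at most $2D_0B$ across the interval. But this sum drops by $2$ at each good orbit of ratio $\rho$, in particular at each odd iterate of $z_i$. This is impossible for large $L$.

It follows that every $M_j$ is finite, and that $M_j=0$ for $j\le1-n$.

\emph{Step 2: a balance equation.} Fix $j\ge n-2$. We apply Lemma \ref{window}, choosing first $L$ large and then $\eta$ small. The integer $d_\rho$ nearest to $k_i\Delta(z_i)$ depends only on $\rho=\rho_i$, since it is close to $\rho T$. By (\ref{cz}), the orbits $z_i^{k_i\pm l}$, $l>0$, with period in $[T-L,T+L]$ satisfy
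\[
\mu(z_i^{k_i\pm l})=d_{\rho_i}\pm\mu(z_i^l).
\]
They are good exactly when $z_i^l$ is good, because $k_i$ is even.

For large $L$, both $V_\rho(T-L)$ and $V_\rho(T+L)$ vanish in degree $n-1-d_\rho-j$. So as many dimensions are added in this degree as are removed. By Lemma \ref{step}, the interval contains the periods of equally many good orbits of ratio $\rho$ with index $d_\rho+j$ and with index $d_\rho+j+2$. Summing over $\rho$, we obtain
\begin{equation}\label{balance}
M_j+M_{-j}+N_j=M_{j+2}+M_{-j-2}+N_{j+2}.
\end{equation}
Here $N_j$ is the number of $i$ such that $z_i^{k_i}$ is good and has index $d_{\rho_i}+j$.

\emph{Step 3: conclusion.} Suppose that $Y$ has no definite orbit. By (\ref{cz}), $\mu(z_i^{k_i})-d_{\rho_i}\le n-1$. Equality requires that $z_i$ has $n-1$ rotation numbers $\theta_l$ and that $\{k_i\theta_l\}<\eta$ for all $l$. Such a $z_i$ has a sum resonance $m$, since it is not definite. Then $\sum m_l\{k_i\theta_l\}$ is a positive integer, so $\eta\sum m_l>1$. Fixing one resonance for each of these finitely many orbits, we exclude this by taking $\eta$ small. Thus $N_j=0$ for $j\ge n-1$, and (\ref{balance}) gives
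\begin{equation}\label{periodic}
M_j=M_{j+2}\quad(j\ge n-1),\qquad M_{n-2}\le M_n .
\end{equation}
In particular $M_{n-1}=M_{n+1}$.

The good orbits, graded by the index, generate a chain complex over $\Q$ whose homology is $\Q$ in degrees $n+1,n+3,\dots$ and zero otherwise (\cite{GK,GG1}). Let $b_j$ be its Betti numbers and $Q_j$ the rank of its differential on degree $j$, so that $M_j=b_j+Q_j+Q_{j+1}$. For $j=n,n+2,\dots$, (\ref{periodic}) gives
\[
Q_{j+2}-Q_j=M_{n+1}-M_n-1 .
\]
The $Q_j$ are bounded, so the right hand side is zero. Therefore
\[
1=M_{n-1}-M_n=Q_{n-1}-Q_{n+1},
\]
and $M_{n-2}\ge Q_{n-1}\ge1$. Also $M_{n+1}\ge b_{n+1}=1$. By (\ref{periodic}), $M_j\ge1$ for every $j\ge n-2$. So neither assumption of the theorem holds, and the proof is complete.
\end{pf}

\end{document}
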